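\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\keywords{Radon-like transform, rotational curvature, Brascamp--Lieb inequality}
\subjclass[2020]{42B20, 44A12}

\title{The endpoint multilinear Phong--Stein estimate for smooth hypersurfaces}
\author{Claude}
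\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_1,\dots,T_m$ be averaging operators over families of hypersurfaces in $\R^n$. Rose introduced a multilinear rotational curvature condition, and showed that for polynomial families it implies
\[
\int\prod_{k=1}^m|T_kf_k|^{q_k}\lesssim\prod_{k=1}^m\|f_k\|_{(d_k+1)/d_k}^{q_k},
\]
where $d_k-1$ is the rank of the rotational curvature of $T_k$. For smooth families the estimate was known only up to the endpoint, and under additional hypotheses. We prove it at the endpoint for all $C^3$ families, with no additional hypotheses.

More generally, for $f_k\in L^{r_k}$ with $1\le r_k\le (d_k+1)/d_k$, we determine exactly when such an estimate holds for every family with given conormals and curvature spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. For $1\le k\le m$, let $\pi_k$ be a real function defined near a point $(x^*,y_k^*)\in\R^n\times\R^n$ at which $\pi_k=0$, $\nabla_x\pi_k\ne0$ and $\nabla_y\pi_k\ne0$. Given a bounded Borel function $\eta_k$ supported near this point, define
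\[
T_kf(x):=\int_{\{y:\,\pi_k(x,y)=0\}}f(y)\,\eta_k(x,y)\,d\mathcal H^{n-1}(y).
\]
With all derivatives evaluated at $(x^*,y_k^*)$, put
\begin{equation}\label{defL}
b_k:=\nabla_x\pi_k,\qquad
L_k:=\R b_k+\{(v\cdot\nabla_y)\nabla_x\pi_k:\ v\cdot\nabla_y\pi_k=0\},
\end{equation}
and $d_k:=\dim L_k$. We call $b_k$ the conormal and $L_k$ the curvature space of $T_k$.

The condition $L_k=\R^n$ is the rotational curvature condition of Phong and Stein \cite{PS}. For smooth $\pi_k$ it implies that $T_k$ maps $L^{(n+1)/n}$ to $L^{n+1}$, a bound which goes back to Littman \cite{Lit} in the convolution case. In the multilinear problem one asks for estimates
\begin{equation}\label{est}
\int_{\R^n}\prod_{k=1}^m|T_kf_k(x)|^{q_k}\,dx\lesssim\prod_{k=1}^m\|f_k\|_{r_k}^{q_k},\qquad q_k>0.
\end{equation}
Now transversality between the families can make up for missing curvature. Rose \cite{Rose} found a condition which combines the two effects:
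\begin{equation}\label{rose}
\sum_{k=1}^m\frac{q_kd_k}{d_k+1}=n,\qquad
\sum_{k:\,b_k\in V}\frac{q_k}{d_k+1}\dim(L_k\cap V)\le\dim V
\end{equation}
for every subspace $V\subset\R^n$. The second sum is restricted to those $k$ with $b_k\in V$. So \eqref{rose} is weaker than the Brascamp--Lieb condition \cite{BCCT} for the spaces $L_k$.

The following results are known.
\begin{enumerate}[label=(\roman*)]
\item\label{k1} If the $\pi_k$ are polynomials, $r_k>1$ and $\sum q_k/r_k=n$, then \eqref{est} is equivalent to a testing condition.
\item\label{k2} If the $\pi_k$ are polynomials and \eqref{rose} holds, then \eqref{est} holds locally with $r_k=(d_k+1)/d_k$.
\item\label{k3} If the $\pi_k$ are $C^\infty$, \eqref{rose} holds, the $q_k$ are rational, and each $\pi_k$ satisfies a finite type condition $(\mathcal C)$, then \eqref{est} holds locally for tuples $(r_k)$ arbitrarily close to $((d_k+1)/d_k)$.
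\end{enumerate}
Result \ref{k1} is due to Gressman \cite{Gr}. It rests on the endpoint Kakeya--Brascamp--Lieb inequalities of Guth \cite{Guth}, Zhang \cite{Zh} and Zorin-Kranich \cite{ZK}, and its constant grows with the degrees of the $\pi_k$. Results \ref{k2} and \ref{k3} are Theorems 1.1 and 1.3 of Rose \cite{Rose}, and both rely on \ref{k1}. The endpoint for smooth families is left open there. When $r_k=1$ for all $k$, curvature plays no role and \eqref{est} is a curved Kakeya--Brascamp--Lieb inequality; for the endpoint theory of these see \cite{BBBCF} and the recent preprint \cite{curved}.

In this paper we prove the smooth endpoint estimate.

\subsection{Statement of the main result}

\begin{theorem}\label{thm}
Suppose that $\pi_1,\dots,\pi_m$ are $C^3$ and that \eqref{rose} holds. If each $\eta_k$ is supported in a sufficiently small neighborhood of $(x^*,y^*_k)$, then
\[
\int_{\R^n}\prod_{k=1}^m|T_kf_k|^{q_k}\lesssim\prod_{k=1}^m\|f_k\|_{(d_k+1)/d_k}^{q_k}.
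\]
\end{theorem}

Theorem \ref{thm} contains \ref{k2}. Compared with \ref{k3}, it reaches the endpoint, removes condition $(\mathcal C)$ and the rationality of the $q_k$, and lowers the regularity from $C^\infty$ to $C^3$. The proof uses neither \ref{k1} nor the polynomial method.

Here is a concrete case. It applies, for instance, to two different sectors of the cone over any smooth closed strictly convex surface with positive curvature.

\begin{corollary}\label{cones}
Let $n\ge3$. For $k=1,2$, let $\Gamma_k\subset\R^n$ be a $C^3$ hypersurface whose second fundamental form at a point $a_k$ has a one-dimensional kernel $\R v_k$. Suppose $v_1\notin T_{a_2}\Gamma_2$ and $v_2\notin T_{a_1}\Gamma_1$. If $\mu_k$ is surface measure on a small neighborhood of $a_k$ in $\Gamma_k$, then
\[
\|(f_1*\mu_1)(f_2*\mu_2)\|_{L^q(\R^n)}\lesssim\|f_1\|_{\frac n{n-1}}\|f_2\|_{\frac n{n-1}},\qquad q=\frac{n^2}{2(n-1)}.
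\]
The estimate fails for every larger $q$.
\end{corollary}

For comparison, the linear bound $L^{n/(n-1)}\to L^n$ and H\"older's inequality give only $q=n/2$.

\bigskip

Theorem \ref{thm} will follow from a theorem with more general exponents. Write
\[
\al_k:=\frac{q_k}{r_k},\qquad \be_k:=q_k-\al_k,\qquad c_k(V):=d_k-\dim(L_k\cap V).
\]

\begin{theorem}\label{mainthm}
Let $\pi_1,\dots,\pi_m$ be $C^3$, and let $q_k>0$ and $1\le r_k\le(d_k+1)/d_k$. Suppose that
\begin{equation}\label{cond}
\sum_{k:\,b_k\in V}\big(\al_k-\be_k\,c_k(V)\big)\le\dim V\qquad\text{for every subspace }V\subset\R^n.
\end{equation}
If each $\eta_k$ is supported in a sufficiently small neighborhood of $(x^*,y^*_k)$, then \eqref{est} holds.
\end{theorem}

No weaker hypothesis on $(b_k,L_k)$ suffices. For the exponents of Theorem \ref{thm} this was shown in \cite[Proposition 2.5]{Rose}.

\begin{theorem}\label{sharp}
Let $0\neq b_k\in L_k\subset\R^n$, $q_k>0$ and $1\le r_k<\infty$ be such that \eqref{cond} fails. Then there are polynomials $\pi_k$, with conormals $b_k$ and curvature spaces $L_k$ at the origin, for which \eqref{est} fails whenever the $\eta_k$ are continuous, nonnegative, and positive at the origin.
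\end{theorem}

\begin{remark}
Thus for $1\le r_k\le(d_k+1)/d_k$, condition \eqref{cond} is necessary and sufficient for \eqref{est} to hold for all $C^3$ families with the given $(b_k,L_k)$. We do not claim such a characterization for larger $r_k$, nor that \eqref{cond} is necessary for each individual family.
\end{remark}

Section \ref{sec2} deduces Theorem \ref{thm} and Corollary \ref{cones} from Theorem \ref{mainthm}. Section \ref{sec3} describes the idea behind Theorem \ref{mainthm}, and Sections \ref{sec4} and \ref{sec5} contain its proof. Section \ref{sec6} constructs the examples for Theorem \ref{sharp}.

\section{Proof of Theorem \ref{thm}}\label{sec2}

\begin{proof}[Proof of Theorem \ref{thm} using Theorem \ref{mainthm}]
For $r_k=(d_k+1)/d_k$ we have $\be_k=q_k/(d_k+1)$ and $\al_k=d_k\be_k$. Hence
\[
\al_k-\be_kc_k(V)=\frac{q_k}{d_k+1}\dim(L_k\cap V),
\]
and \eqref{rose} implies \eqref{cond}.
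\end{proof}

\begin{proof}[Proof of Corollary \ref{cones}]
Take $\pi_k(x,y)=\psi_k(x-y)$, where $\psi_k$ is a defining function of $\Gamma_k$. Then $b_k$ is normal to $\Gamma_k$ at $a_k$, $L_k=v_k^\perp$ and $d_k=n-1$. The hypothesis says that $b_2\notin L_1$ and $b_1\notin L_2$.

Let $q_1=q_2=q$, so that $q_k/(d_k+1)=\frac n{2(n-1)}\le1$. The equality in \eqref{rose} holds. The inequality is clear if $V$ contains at most one of $b_1,b_2$. If $V$ contains both, then $V$ lies in neither $L_1$ nor $L_2$, and the sum equals
\[
\frac n{n-1}(\dim V-1)\le\dim V.
\]
Put $r=n/(n-1)$. By Theorem \ref{thm} and translation invariance,
\[
\int_Q|(f_1*\mu_1)(f_2*\mu_2)|^q\lesssim\|f_1\|^q_{L^r(CQ)}\|f_2\|^q_{L^r(CQ)}
\]
for all cubes $Q$ of a fixed small side length. Since $2q/r=n\ge1$, we may sum over a tiling of $\R^n$ using the Cauchy--Schwarz inequality.

For sharpness, let $f_k$ be the indicator of the $\de$-neighborhood of $-\operatorname{supp}\mu_k$. Then $f_k*\mu_k\gtrsim1$ on $B(0,\de)$ and $\|f_k\|_r\lesssim\de^{1/r}$. So the estimate forces $2q/r\le n$.
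\end{proof}

\section{A heuristic for Theorem \ref{mainthm}}\label{sec3}

This section is informal and is not used later.

Write one of the operators as $Tf(x)=\int f(t,\phi(x,t))\,dt$. A classical approach, used by Drury \cite{Dr} and Oberlin \cite{Ob}, dominates a power of $Tf(x)$ by an integral over tuples of points $y^i=(t^i,z^i)$ on the hypersurface of $x$. After exchanging the order of integration, one has to integrate over the sets
\[
\{x:\ \phi(x,t^i)=z^i\text{ for all }i\}.
\]
For polynomial $\phi$ these are controlled by B\'ezout's theorem. For smooth $\phi$ and nearly collinear $t^i$, they can have arbitrarily many components.

Two points cause no difficulty, however close they are, because the second equation can be replaced by a divided difference. To keep this property for more points, we use only \emph{staircase} tuples. After a permutation of coordinates, this means that $t^i-t^0$ vanishes in the first $i-1$ coordinates and that its $i$-th coordinate is the largest one. The differences can then have very different lengths, but their directions are uniformly independent. Staircases with three or more points form a null set among all tuples. Nevertheless, the chain rule for entropy shows that they dominate $Tf$ with no loss.

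For every subspace $H$ with $b\in H\subset L$, this bounds a power of $Tf$ by a superposition of uniformly $C^2$ submanifolds almost orthogonal to $H$. We would like to finish with a Kakeya--Brascamp--Lieb inequality for these submanifolds. However, under \eqref{cond} there may be no single choice of $H_1,\dots,H_m$ which satisfies the Brascamp--Lieb condition. What is true is that \emph{for each flag} in $\R^n$ some choice satisfies it on all members of that flag. We therefore attach a flag to each point $x$, namely the eigenflag of the derivative of an optimal transport map, and let the spaces $H_k$ depend on $x$.

\section{The proof of Theorem \ref{mainthm}}\label{sec4}

\subsection{Preliminary}
Write $B_\rho=B(0,\rho)\subset\R^n$. Translate so that $x^*=y_k^*=0$, and rotate the $y$ variables, separately for each $k$, so that $\partial_{y_n}\pi_k(0,0)\ne0$. Near the origin, $\{\pi_k=0\}$ is the graph $y=(t,\phi_k(x,t))$ of a $C^3$ function with $\phi_k(0,0)=0$. On this graph $\nabla_x\phi_k=-\nabla_x\pi_k/\partial_{y_n}\pi_k$. Differentiating in $t$, we find that at $(0,0)$
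\begin{equation}\label{normal}
\R b_k=\R\,\nabla_x\phi_k,\qquad
L_k=\operatorname{span}\{\nabla_x\phi_k,\ \partial_{t_1}\nabla_x\phi_k,\dots,\partial_{t_{n-1}}\nabla_x\phi_k\}.
\end{equation}
It therefore suffices to prove \eqref{est} for nonnegative $f_k$, with $x$ restricted to $B_\rho$, and with
\[
T_kf(x)=\int_{|t|\le\rho}f(t,\phi_k(x,t))\,dt,
\]
for some small $\rho\in(0,1]$. From now on $T_k$ denotes this operator.

For a positive definite matrix $S$ and a subspace $H$, let $\det(S|_H)$ be the determinant of the quadratic form $S$ in an orthonormal basis of $H$. It equals $1$ if $H=\{0\}$. Jacobi's identity for complementary minors reads
\begin{equation}\label{jacobi}
\det(A|_{H^\perp})=\det A\cdot\det(A^{-1}|_H).
\end{equation}
The distance between two subspaces is the operator norm of the difference of their orthogonal projections. For $0<\e<1$ define
\[
D^\e_H(S):=\inf\{\det(S|_{H'}):\ \dim H'=\dim H,\ \operatorname{dist}(H',H)\le\e\}.
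\]
We abbreviate $D^\e_{\R b}$ to $D^\e_b$.

\begin{definition}
A matrix field $A$ on $\R^n$ is \emph{admissible} if $A=D^2u\ge\Id$ for a smooth function $u$ with $|\nabla u|\le2\sqrt n+4$ on $B_4$.
\end{definition}

The next lemma is a standard consequence of Brenier's theorem. Transport maps were used for Brascamp--Lieb inequalities by Barthe \cite{Ba}, and for Loomis--Whitney type inequalities by Serre \cite{Se}. The way we use the lemma is in the spirit of these works.

\begin{lemma}\label{transport}
Let $w\ge0$ be continuous on $\overline{B_\rho}$, with $\int_{B_\rho}w=1$. Then there is an admissible $A$ with $\det A\ge w$ on $B_\rho$.
\end{lemma}

\begin{proof}
Choose a continuous, everywhere positive probability density $\tilde w$ on $\R^n$, with finite second moment, such that $\tilde w>w/2$ on $\overline{B_\rho}$. By the theorems of Brenier \cite{Br} and McCann \cite{Mc}, there is a convex function $u_0$ whose gradient pushes $\tilde w\,dx$ to Lebesgue measure on $[0,1]^n$, and whose Alexandrov Hessian has determinant $\tilde w$ almost everywhere. In particular $|\nabla u_0|\le\sqrt n$.

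Let $u_\de=u_0*\chi_\de$ be a standard mollification. The distributional Hessian of $u_0$ dominates its Alexandrov Hessian, and $\det^{1/n}$ is monotone and concave on positive semidefinite matrices. Hence
\[
(\det D^2u_\de)^{1/n}\ge\tilde w^{1/n}*\chi_\de .
\]
The right side converges to $\tilde w^{1/n}$ uniformly on $\overline{B_\rho}$. So $\det D^2u_\de\ge w/2$ there when $\de$ is small. Take $u=2u_\de+|x|^2/2$.
\end{proof}

If $A=D^2u$ is admissible, then $\nabla u$ is injective, and so
\begin{equation}\label{mass}
\int_{B_\rho}\det A=|\nabla u(B_\rho)|\lesssim1.
\end{equation}

\subsection{Choosing the subspaces}
The assumption $1\le r_k\le(d_k+1)/d_k$ says that
\begin{equation}\label{ab}
\be_k\ge0,\qquad\al_k\ge d_k\be_k .
\end{equation}
The following Brascamp--Lieb type inequality plays the role of \cite[Lemma 2.8]{Rose}. The point is that it involves only finitely many subspaces, and is stable when each of them is perturbed.

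\begin{lemma}\label{linalg}
Assume \eqref{cond} and \eqref{ab}. There exist $\e>0$, $C<\infty$ and, for each $k$, a finite family $\cF_k$ of subspaces $H$ with $b_k\in H\subset L_k$, with the following property. For every symmetric matrix $0<S\le\Id$ there are $H_k\in\cF_k$ such that, with $e_k=\dim H_k$,
\begin{equation}\label{BL}
\det S\le C\prod_{k=1}^mD^\e_{H_k}(S)^{\be_k}\,D^\e_{b_k}(S)^{\al_k-e_k\be_k}.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=(v_1,\dots,v_n)$ be an orthonormal eigenbasis of $S$, with eigenvalues $\lambda_1\le\dots\le\lambda_n\le1$. By compactness of $O(n)$, it is enough to treat all $v$ in some neighborhood of a fixed orthonormal basis $v^\circ$. Put $V_j=\operatorname{span}(v_1^\circ,\dots,v^\circ_j)$ and $V_0=\{0\}$. Put $\lambda_{n+1}=1$ and $\tau_j=\lambda_j/\lambda_{j+1}\le1$. Then
\begin{equation}\label{detS}
\det S=\prod_{j=1}^n\tau_j^{\,j}.
\end{equation}

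We first claim that for any fixed subspace $H$, if $v$ is close to $v^\circ$ and $\e$ is small, then
\begin{equation}\label{lowerD}
D_H^\e(S)\gtrsim\prod_{j=1}^n\tau_j^{\dim(H\cap V_j)},
\end{equation}
uniformly in the eigenvalues. Let $J$ be the set of $j$ with $H\cap V_j\ne H\cap V_{j-1}$, so that $\#J=\dim H$. In the basis $v^\circ$, the last nonzero coordinate of a nonzero vector in $H$ has its index in $J$. So the projection of $H$ to $\operatorname{span}\{v_j^\circ:j\in J\}$ is an isomorphism. By continuity, the Jacobian of the projection of $H'$ to $\operatorname{span}\{v_j:j\in J\}$ is $\gtrsim1$ for $H'$ near $H$ and $v$ near $v^\circ$. The Cauchy--Binet formula gives $\det(S|_{H'})\gtrsim\prod_{j\in J}\lambda_j$. This is \eqref{lowerD}, because $\#(J\cap[1,j])=\dim(H\cap V_j)$.

Now we choose $H_k$. Let $j_k$ be the least $j$ with $b_k\in V_j$, and put $N_k=L_k\cap V_{j_k-1}$. Since $b_k\notin N_k$, we can find $H_k$ with
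\[
b_k\in H_k,\qquad L_k=H_k\oplus N_k .
\]
All exponents in \eqref{BL} are nonnegative by \eqref{ab}. So by \eqref{lowerD}, the $k$-th factor in \eqref{BL} is $\gtrsim\prod_j\tau_j^{a_{kj}}$, where
\[
a_{kj}=\be_k\dim(H_k\cap V_j)+(\al_k-e_k\be_k)\,1_{b_k\in V_j}.
\]

\noindent\fbox{Case 1: $j<j_k$} Then $b_k\notin V_j$ and $H_k\cap V_j\subset H_k\cap N_k=\{0\}$. So $a_{kj}=0$.

\smallskip
\noindent\fbox{Case 2: $j\ge j_k$} Then $b_k\in V_j$ and $N_k\subset V_j$, so $L_k\cap V_j=(H_k\cap V_j)\oplus N_k$. Hence $e_k-\dim(H_k\cap V_j)=c_k(V_j)$, and $a_{kj}=\al_k-\be_kc_k(V_j)$.

\smallskip
Thus $\sum_ka_{kj}$ is exactly the left side of \eqref{cond} for $V=V_j$, and so it is at most $j$. Since $\tau_j\le1$, \eqref{BL} follows from \eqref{detS}.
\end{proof}

\subsection{Reduction to a weighted linear estimate}
The analytic input concerns one operator at a time. We drop the index $k$ in its statement.

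\begin{proposition}\label{key}
Let $b\in H\subset L$, $e=\dim H$ and $0<\e<1$. If $\rho$ is small enough, then for every admissible $A$ and every Borel function $g\ge0$,
\begin{align}
\int_{B_\rho}Tg\cdot\det A\cdot D^\e_b(A^{-1})\,dx&\lesssim\|g\|_1,\label{key1}\\
\int_{B_\rho}\big(T(g^{\frac e{e+1}})\big)^{e+1}\cdot\det A\cdot D^\e_H(A^{-1})\,dx&\lesssim\|g\|_1^{e}.\label{key2}
\end{align}
The constants and the threshold for $\rho$ do not depend on $A$ or $g$.
\end{proposition}

We postpone its proof to Section \ref{sec5}.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Take $\e$ and $\cF_k$ from Lemma \ref{linalg}. Choose $\rho$ so small that Proposition \ref{key} holds for every $k$ and every $H\in\cF_k$.

A nonnegative function in $L^{r}$ has a lower semicontinuous majorant of almost the same norm, and this majorant is an increasing limit of nonnegative functions in $C_c$. So we may assume that $0\le f_k\in C_c$ and $\|f_k\|_{r_k}=1$. Put
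\[
g_k=f_k^{r_k},\qquad\Psi=\prod_k(T_kf_k)^{q_k},\qquad\Lambda=\int_{B_\rho}\Psi .
\]
Then $\Psi$ is continuous and $\Lambda<\infty$. We must show $\Lambda\lesssim1$, and may assume $\Lambda>0$. By Lemma \ref{transport} there is an admissible $A$ with
\begin{equation}\label{detA}
\det A\ge\Psi/\Lambda\qquad\text{on }B_\rho .
\end{equation}
Let $S=A^{-1}\le\Id$, and define
\[
K=1+\sum_kT_kg_k\cdot D^\e_{b_k}(S)+\sum_k\sum_{H\in\cF_k}\Big(T_k\big(g_k^{\frac{\dim H}{\dim H+1}}\big)\Big)^{\dim H+1}D^\e_H(S).
\]
By \eqref{mass} and Proposition \ref{key},
\begin{equation}\label{intK}
\int_{B_\rho}K\det A\lesssim1 .
\end{equation}

Fix $x\in B_\rho$, and let $H_k$, $e_k$ be given by Lemma \ref{linalg} for the matrix $S(x)$. The number $\theta=(e_k+1)(1-1/r_k)$ lies in $[0,1]$ and satisfies $\frac1{r_k}=\theta\frac{e_k}{e_k+1}+1-\theta$. Apply H\"older's inequality with exponents $1/\theta$ and $1/(1-\theta)$ to the integral defining $T_kf_k(x)$. Raising the result to the power $q_k$ gives
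\[
(T_kf_k)^{q_k}\le\Big(T_k\big(g_k^{\frac{e_k}{e_k+1}}\big)\Big)^{(e_k+1)\be_k}(T_kg_k)^{\al_k-e_k\be_k}
\le\Big(\frac K{D^\e_{H_k}(S)}\Big)^{\be_k}\Big(\frac K{D^\e_{b_k}(S)}\Big)^{\al_k-e_k\be_k}.
\]
Multiply over $k$. Since $e_k\ge1$, the total power of $K$ is at most $\sum\al_k$. This is at most $n$, by \eqref{cond} with $V=\R^n$. As $K\ge1$, \eqref{BL} gives
\[
\Psi\lesssim K^n\det A .
\]
Multiplying by the $(n-1)$-th power of $\Psi\le\Lambda\det A$, which is \eqref{detA}, and taking $n$-th roots, we obtain
\[
\Psi(x)\lesssim\Lambda^{1-1/n}K(x)\det A(x).
\]
This holds for every $x\in B_\rho$. Integrating and using \eqref{intK} gives $\Lambda\lesssim\Lambda^{1-1/n}$, so $\Lambda\lesssim1$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{sec5}

For an admissible field $A=D^2u$, write
\[
\omega_H=\det A\cdot D^\e_H(A^{-1}).
\]

\subsection{Level sets of submersions}

\begin{lemma}\label{subm}
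Let $M$ be an $e\times n$ matrix of rank $e$ with row space $H$. There is $\de=\de(M,\e)>0$ with the following property. Let $\rho\le1$, and let $F:B_{4\rho}\to\R^e$ be $C^2$, with $\|DF-M\|\le\de$ and $\|D^2F\|\le C_0$. Then for all admissible $A$ and all Borel $\Gamma\ge0$,
\[
\int_{B_\rho}\Gamma(F(x))\,\omega_H(x)\,dx\lesssim_{M,C_0}\int_{\R^e}\Gamma .
\]
\end{lemma}

\begin{proof}
If $\de$ is small, the row space of $DF(x)$ is within $\e$ of $H$. By \eqref{jacobi},
\begin{equation}\label{omega}
\omega_H(x)\le\det\big(A(x)|_{\ker DF(x)}\big).
\end{equation}
Complete $M$ by $n-e$ rows $M'$ to an invertible matrix $\widehat M$, and put $\Phi(x)=(F(x),M'x)$. For small $\de$ we have $\|\widehat M^{-1}D\Phi-\Id\|\le1/2$. So $\Phi$ is a $C^2$ diffeomorphism of $B_{4\rho}$ onto its image, and by the contraction principle the ellipsoid $\Omega=\Phi(0)+\widehat MB_{2\rho}$ satisfies
\[
\Phi(B_\rho)\subset\Omega\subset\Phi(B_{4\rho}).
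\]
Let $X(z,s)=\Phi^{-1}(z,s)$ for $(z,s)\in\Omega\subset\R^e\times\R^{n-e}$. The first and second derivatives of $X$ are $O(1)$. After changing variables, it suffices to show for each $z$ that
\begin{equation}\label{fibre}
\int_{\Omega_z}\omega_H(X(z,s))\,ds\lesssim1,\qquad\Omega_z=\{s:(z,s)\in\Omega\}.
\end{equation}
If $e=n$ this holds because $\omega_H=1$.

Let $e<n$ and $P=\partial_sX$. The columns of $P$ span $\ker DF$. Also $M'P=\Id$, so $\det(P^TP)\gtrsim1$. By \eqref{omega}, $\omega_H(X)\lesssim\det(P^TA(X)P)$. Consider
\[
v(s)=u(X(z,s))+C_1|s|^2
\]
on the convex set $\Omega_z$. Since $\nabla u$ and $D^2X$ are bounded, a large constant $C_1$ gives
\[
D^2v=P^TA(X)P+\sum_l\partial_lu(X)\,D_s^2X_l+2C_1\Id\ \ge\ P^TA(X)P>0 .
\]
So $\nabla v$ is injective on $\Omega_z$, and it is bounded there. The integral in \eqref{fibre} is therefore $\lesssim\int_{\Omega_z}\det D^2v=|\nabla v(\Omega_z)|\lesssim1$.
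\end{proof}

\subsection{Domination by staircases}
For a probability density $p$, write $\Ent(p)=-\int p\log p$. This is finite if $p$ is bounded with bounded support. We need the one-dimensional logarithmic Hardy--Littlewood--Sobolev inequality of Beckner \cite{Be} and Carlen and Loss \cite{CL}. The sharp constant does not matter here, so we include a short proof.

\begin{lemma}\label{logHLS}
Let $\xi,\xi'$ be independent real random variables with the same density $p$, which is bounded with bounded support. Then
\[
\E\log|\xi-\xi'|\ge\Ent(p)-1-\log8 .
\]
\end{lemma}

\begin{proof}
Let $Z=|\xi-\xi'|\sqrt{p(\xi)p(\xi')}$. By symmetry, for $\de>0$,
\[
\mathbb P(Z\le\de)\le2\,\mathbb P\big(Z\le\de,\ p(\xi')\le p(\xi)\big)
\le2\,\E\int\min\Big\{p(\xi),\frac{\de^2}{p(\xi)|s-\xi|^2}\Big\}\,ds=8\de .
\]
So $8Z$ stochastically dominates a uniform variable on $[0,1]$, and $\E\log Z\ge-1-\log8$. Finally, $\E\log Z=\E\log|\xi-\xi'|-\Ent(p)$.
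\end{proof}

Let $\kappa\ge1$ and $Q=[-\rho,\rho]^\kappa$. For $I\subset\{1,\dots,\kappa\}$ write $t_I=(t_a)_{a\in I}$. For $a\notin I$ and $t\in Q$, let
\[
\cC_{I,a}(t)=\{t'\in Q:\ t'_I=t_I,\ |t'-t|_\infty=|t'_a-t_a|\}.
\]
Integrals over this set, and over the slice $\{t'\in Q:t'_I=t_I\}$, are taken with respect to Lebesgue measure in the coordinates outside $I$. For a permutation $\si$ of $\{1,\dots,\kappa\}$, put $I_i=I_i(\si)=\{\si(1),\dots,\si(i-1)\}$.

\begin{lemma}\label{stair}
For each nonempty $I$, let $G_I$ be a positive continuous probability density on $[-\rho,\rho]^I$, and let $G_\emptyset=1$. Then for every positive continuous function $\ga$ on $Q$,
\begin{equation}\label{staireq}
\Big(\int_Q\ga^{\frac{\kappa+1}{\kappa+2}}\Big)^{\kappa+2}\lesssim_\kappa
\sum_\si\int_Q\ga(t)\prod_{i=1}^\kappa\bigg(\frac1{G_{I_i}(t_{I_i})}\int_{\cC_{I_i,\si(i)}(t)}\ga(t')\,|t'-t|_\infty\,dt'\bigg)dt .
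\end{equation}
\end{lemma}

\begin{proof}
We first select one permutation. Put
\[
W_{I,a}(t)=\int_{\cC_{I,a}(t)}\ga(t')|t'-t|_\infty\,dt' .
\]
For each $t$ define a permutation $\si_t$ greedily: $\si_t(i)$ is the least $a\notin I_i(\si_t)$ which maximizes $W_{I_i(\si_t),a}(t)$. The sets $\cC_{I,a}(t)$ with $a\notin I$ cover the slice $\{t'_I=t_I\}$. So for $\si=\si_t$,
\begin{equation}\label{greedy}
W_{I_i,\si(i)}(t)\ge\frac1\kappa\int_{t'_{I_i}=t_{I_i}}\ga(t')\,|t'_{\si(i)}-t_{\si(i)}|\,dt' .
\end{equation}
There is a permutation $\si$ such that the Borel set $E=\{t:\si_t=\si\}$ satisfies
\[
c:=\int_E\ga^{\frac{\kappa+1}{\kappa+2}}\ge\frac1{\kappa!}\int_Q\ga^{\frac{\kappa+1}{\kappa+2}} .
\]
Relabel the coordinates so that $\si$ is the identity. Write $t_{<i}=t_{I_i}$ and $G_i=G_{I_i}$.

Let $p=c^{-1}\ga^{\frac{\kappa+1}{\kappa+2}}1_E$. This is a bounded probability density. Let $p_i$ be its marginal in $t_{<i}$, with $p_1=1$. Sample $t^0$ from $p$. Given $t^0$, sample $t^1,\dots,t^\kappa$ independently, with $t^i$ drawn from $p$ conditioned on $t^i_{<i}=t^0_{<i}$. Then each $t^i$ has density $p$, and the joint density of the free coordinates is
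\[
p(t^0)\prod_{i=1}^\kappa\frac{p(t^i)}{p_i(t^0_{<i})}.
\]
Now use \eqref{greedy} for $t\in E$, and then the bound $\ga\ge(cp)^{1+\frac1{\kappa+1}}$ at each of the $\kappa+1$ points. We find that the right side of \eqref{staireq} is at least $\kappa^{-\kappa}c^{\kappa+2}\,\E Y$, where
\[
Y=\prod_{l=0}^\kappa p(t^l)^{\frac1{\kappa+1}}\ \prod_{i=1}^\kappa|t^i_i-t^0_i|\ \prod_{i=1}^\kappa\frac{p_i(t^0_{<i})}{G_i(t^0_{<i})}.
\]

By Jensen's inequality it remains to bound $\E\log Y$ from below. The first product contributes exactly $-\Ent(p)$. The third contributes a sum of relative entropies, which is nonnegative. For the second, note that conditionally on $t^0_{<i}$, the variables $t^0_i$ and $t^i_i$ are independent with the same density. Lemma \ref{logHLS} gives
\[
\E\log|t^i_i-t^0_i|\ge\Ent(t^0_i\mid t^0_{<i})-1-\log8 .
\]
By the chain rule, these conditional entropies add up to $\Ent(p)$. Hence $\E\log Y\ge-\kappa(1+\log8)$.
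\end{proof}

\subsection{The weighted estimate}
We may rescale $b$ so that $b=\nabla_x\phi(0,0)$. For fixed $|t|\lesssim\rho$, the map $F=\phi(\cdot,t)$ has $\nabla F=b+O(\rho)$ on $B_{4\rho}$. So for small $\rho$, Lemma \ref{subm} gives
\begin{equation}\label{onept}
\int_{B_\rho}g(t,\phi(x,t))\,\omega_{\R b}(x)\,dx\lesssim\int g(t,z)\,dz .
\end{equation}
Integrating in $t$ proves \eqref{key1}.

We turn to \eqref{key2}. With $h=g^{e/(e+1)}$, it says that
\begin{equation}\label{key3}
\|Th\|_{L^{e+1}(B_\rho,\,\omega_Hdx)}\lesssim\|h\|_{(e+1)/e}.
\end{equation}

\medskip
\noindent\fbox{Step 1: Slicing} Put $\kappa=e-1$. Since $b\in H\subset L$, \eqref{normal} shows that after a rotation of the $t$ variables, the vectors
\[
b,\quad\partial_{t_1}\nabla_x\phi(0,0),\quad\dots,\quad\partial_{t_\kappa}\nabla_x\phi(0,0)
\]
form a basis of $H$. Let $M$ be the matrix with these rows. Enlarge the ball $|t|\le\rho$ to the cube $[-\rho,\rho]^{n-1}$. By Minkowski's and H\"older's inequalities in $t_{\kappa+1},\dots,t_{n-1}$, it suffices to prove \eqref{key3} with these variables frozen, uniformly in their values. We suppress them from the notation.

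If $\kappa=0$, the required estimate is \eqref{onept}. Let $\kappa\ge1$, so that now $t\in Q=[-\rho,\rho]^\kappa$. Take $\rho$ so small that $|\phi|\le1$ on $B_{4\rho}\times Q$. By the approximation used in the proof of Theorem \ref{mainthm}, and by adding a small constant, we may assume that $g$ is positive and continuous on $Q\times[-1,1]$ and vanishes elsewhere. We normalize $\int g=1$. We must show
\begin{equation}\label{goal}
\int_{B_\rho}\Big(\int_Qg(t,\phi(x,t))^{\frac{\kappa+1}{\kappa+2}}dt\Big)^{\kappa+2}\omega_H(x)\,dx\lesssim1 .
\end{equation}

\medskip
\noindent\fbox{Step 2: Passing to staircases} Let $\bar g(t)=\int g(t,z)\,dz$, and let $G_I$ be the marginal of $\bar g$ in $t_I$. For each $x$, apply Lemma \ref{stair} to $\ga(t)=g(t,\phi(x,t))$. By Tonelli's theorem, the left side of \eqref{goal} is at most a constant times
\begin{equation}\label{expand}
\sum_\si\int_Q\int_{\cC_{I_1,\si(1)}(t^0)}\!\!\cdots\int_{\cC_{I_\kappa,\si(\kappa)}(t^0)}
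R(t^0,\dots,t^\kappa)\prod_{i=1}^\kappa\frac{|\Delta_i|}{G_{I_i}(t^0_{I_i})}\;dt^\kappa\cdots dt^0,
\end{equation}
where $\Delta_i=t^i_{\si(i)}-t^0_{\si(i)}$ and
\[
R(t^0,\dots,t^\kappa)=\int_{B_\rho}\prod_{l=0}^\kappa g(t^l,\phi(x,t^l))\,\omega_H(x)\,dx .
\]

\medskip
\noindent\fbox{Step 3: Divided differences} Fix $\si$ and a tuple $(t^0,\dots,t^\kappa)$ in \eqref{expand} with all $\Delta_i\ne0$. Let $w^i=(t^i-t^0)/\Delta_i$. This vector vanishes in the coordinates $I_i$, equals $1$ in the coordinate $\si(i)$, and has $|w^i|_\infty=1$. So up to a permutation of columns, the matrix $U'$ with rows $w^1,\dots,w^\kappa$ is triangular, with ones on the diagonal and entries in $[-1,1]$. Thus $U=\operatorname{diag}(1,U')$ satisfies
\[
|\det U|=1,\qquad\|U^{-1}\|\lesssim_\kappa1 .
\]
Define $F=(F_0,\dots,F_\kappa)$ on $B_{4\rho}$ by $F_0(x)=\phi(x,t^0)$ and
\[
F_i(x)=\frac{\phi(x,t^i)-\phi(x,t^0)}{\Delta_i}=\int_0^1(w^i\cdot\nabla_t)\phi\big(x,t^0+\tau(t^i-t^0)\big)\,d\tau .
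\]
Since $\phi\in C^3$, we have $DF=UM+O(\rho)$ and $D^2F=O(1)$, uniformly in the tuple and in the frozen variables. For small $\rho$, Lemma \ref{subm} therefore applies to $U^{-1}F$ with the fixed matrix $M$. As $|\det U|=1$, its conclusion also holds for $F$. We apply it to
\[
\Gamma(z_0,\dots,z_\kappa)=g(t^0,z_0)\prod_{i=1}^\kappa g(t^i,z_0+\Delta_iz_i)
\]
and obtain
\[
R(t^0,\dots,t^\kappa)\lesssim\int\Gamma=\bar g(t^0)\prod_{i=1}^\kappa\frac{\bar g(t^i)}{|\Delta_i|}.
\]

Insert this in \eqref{expand}. The factors $|\Delta_i|$ cancel. The integral of $\bar g(t^i)$ over $\cC_{I_i,\si(i)}(t^0)$ is at most $G_{I_i}(t^0_{I_i})$. So \eqref{expand} is $\lesssim\kappa!\int\bar g=\kappa!$. This proves \eqref{goal} and Proposition \ref{key}.\qed

\section{Examples}\label{sec6}

We use the bilinear models of \cite[Proposition 2.5]{Rose} and test them on Knapp type functions.

\begin{proof}[Proof of Theorem \ref{sharp}]
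Choose linear maps $C_k:\R^{n-1}\to\R^n$ with $\R b_k+C_k(\R^{n-1})=L_k$. For $y=(t,z)$, put
\[
\pi_k(x,y)=x\cdot(b_k+C_kt)-z .
\]
By \eqref{defL}, $\pi_k$ has conormal $b_k$ and curvature space $L_k$ at the origin. Fix a small $\rho>0$ such that $\eta_k(x,t,x\cdot(b_k+C_kt))\gtrsim1$ for $|x|,|t|\le\rho$. Let $V$ be a subspace for which \eqref{cond} fails, and let $P_V$ be the orthogonal projection onto $V$. For small $\de$ put
\[
E_\de=\{x\in B_\rho:|P_Vx|\le\de\},\qquad|E_\de|\sim\de^{\dim V}.
\]

If $b_k\notin V$, let $f_k$ be the indicator of a fixed large ball. Then $\|f_k\|_{r_k}\sim1$ and $T_kf_k\gtrsim1$ on $E_\de$.

If $b_k\in V$, then $P_{V^\perp}C_k$ has rank $c_k=c_k(V)$. So the set
\[
\Theta_k=\{|t|\le\rho:\ |P_{V^\perp}C_kt|\le\de\}
\]
has measure $\sim\de^{c_k}$. For $x\in E_\de$ and $t\in\Theta_k$ we have $|x\cdot(b_k+C_kt)|\le C\de$. Let $f_k$ be the indicator of $\Theta_k\times[-C\de,C\de]$. Then $T_kf_k\gtrsim\de^{c_k}$ on $E_\de$, and $\|f_k\|_{r_k}^{q_k}\sim\de^{\al_k(c_k+1)}$.

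If \eqref{est} held, letting $\de\to0$ would give
\[
\dim V+\sum_{k:\,b_k\in V}q_kc_k\ \ge\sum_{k:\,b_k\in V}\al_k(c_k+1).
\]
Since $q_k=\al_k+\be_k$, this is \eqref{cond} for $V$, a contradiction.
\end{proof}

\end{document}
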